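\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\En}{\mathsf E}
\newcommand{\ii}{\mathrm i}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sharp uncertainty for generic spectra]{The sharp uncertainty principle for generic spectra in finite abelian groups, and applications to signal recovery}
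\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite abelian group of order $n$ and rank $r$, and let $\Sigma$ be a random set of frequencies of fixed density in $(0,1)$. In the first part of this paper we show that, with high probability, every $f:G\to\mathbb C$ whose Fourier transform is supported in $\Sigma$ satisfies
$$\|f\|_2\le C\sqrt{\log n+r\log r}\,\|f\|_1 .$$
In particular, if $f\ne0$, its support has at least $cn/(\log n+r\log r)$ points. The norm inequality has the optimal order for every finite abelian group. For cyclic groups, and for $\Z_N^d$ with $d$ fixed, it removes the iterated logarithm from the bound $\sqrt{\log n\log\log n}$ of Bourgain and Talagrand and of Burstein, Iosevich and Krause. We also find the optimal dependence on the density, from $n^{-1/2}$ up to about $1-\exp(-(\log n)^{1/16})$.

We then determine, up to absolute constants, how sparse signals must be for $\ell^1$ minimization to recover all of them when the frequencies in $\Sigma$ are lost.
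\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our aim is to determine how strongly a signal on a finite abelian group can concentrate when its Fourier transform lives on a generic set. Iosevich and Mayeli \cite{IM23} showed that restriction estimates improve the classical uncertainty principle for such sets, and with it the recovery theorem of Donoho and Stark \cite{DS89}. For generic sets of positive density, the strongest estimates known to us are those of Burstein, Iosevich and Krause \cite{BIK2,BIK3}. They make no use of the group law. They are optimal for $\Z_2^d$, and for that reason no argument that treats all groups alike can improve them.

We find the optimal estimate for each group. It depends on the group only through its order and its rank, and it improves the earlier bound by an unbounded factor whenever the rank is $o(\log|G|)$. The new ingredient is a deterministic decomposition of an arbitrary spectrum into two parts. One part obeys a $(4/3,2)$ restriction estimate, and the other is covered by small sets that have short descriptions.

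Section \ref{prelim} fixes the notation and reviews earlier work. Section \ref{upsection} states the uncertainty principles and the decomposition, and Section \ref{ersection} applies them to signal recovery. The proofs of the results of Section \ref{upsection} occupy Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
Let $G$ be an abelian group of order $n\ge3$. Its \emph{rank} $r$ is the least size of a generating set, so $r\le\log_2n$. For $G=\Z_N^d$ we have $n=N^d$ and $r=d$. The dual group $\Gamma$ is written additively, and $\chi_\xi$ is the character indexed by $\xi\in\Gamma$. Integrals and norms on $G$ use the uniform probability measure, and norms on $\Gamma$ use counting measure. Thus
$$\hat f(\xi)=\int f\overline{\chi_\xi},\qquad f=\sum_\xi\hat f(\xi)\chi_\xi,\qquad\|f\|_2=\|\hat f\|_2 .$$
The \emph{spectrum} of $f$ is the support of $\hat f$. For $V\subset\Gamma$, we write $mV$ for the $m$-fold sumset and $\En(V)$ for the number of solutions of $x_1+x_2=x_3+x_4$ in $V$. We call $V$ symmetric if $V=-V$. We put $\cI=\{\pm1,\pm\ii\}$. The letters $c,C$ denote positive absolute constants unless a dependence is indicated.

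A \emph{random set of density} $\rho\in(0,1)$ contains each element of $\Gamma$ independently with probability $\rho$. We always write
$$\kappa=\log(1/\rho).$$

\subsection{Restriction, generic sets, and the iterated logarithm}
If $f\neq0$ is supported in $E$ and has spectrum in $\Sigma$, then $|E||\Sigma|\ge n$; see \cite{DS89}. The main theorem of \cite{IM23} replaces this by $|E|^{1/p}|\Sigma|\ge n/C_{p,q}$ when $\Sigma\subset\Z_N^d$ satisfies a $(p,q)$ restriction estimate. With $|\Sigma|\approx n^{1/2}$ and $p=4/3$, this reads $|E|\ge cn^{2/3}$. Bourgain's $\Lambda(q)$ theorem \cite{B89} gives $|E|\ge c_qn$ for generic sets of size $n^{2/q}$, $q>2$; see \cite{IM25,BIK1}.

For larger sets the natural quantity is $\|f\|_2/\|f\|_1$. Bourgain and Talagrand \cite{T98} found sets of proportional size on whose span
\begin{equation}\label{BT}
\|f\|_2\le C\sqrt{\log n\log\log n}\,\|f\|_1 .
\end{equation}
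Gu\'edon, Mendelson, Pajor and Tomczak-Jaegermann \cite{GMPT} treated all proportions with a larger power of $\log\log n$, and \eqref{BT} was extended to all fixed proportions in \cite{BIK3}. The parallel work on restricted isometries, including \cite{CT06,RV08,HR}, led to the following result, which we state in our notation.

\begin{theorem}[\cite{BIK2}]\label{BIKthm}
Let $\Sigma$ be a random set of density $\rho\ge1/2$, let $0<\varepsilon<1/4$ and $1\le L\le n$, and suppose that
\begin{equation}\label{BIKcond}
(1-\rho)L\ge C_\varepsilon\log(2n/L)\log(2eL).
\end{equation}
Then, with high probability, $\sum_{\xi\notin\Sigma}|\hat f(\xi)|^2$ is within a factor $1\pm\varepsilon$ of $(1-\rho)\|f\|_2^2$ for all $f$ with $\|f\|_1\le L^{-1/2}\|f\|_2$.
\end{theorem}

At fixed density, \eqref{BIKcond} again requires $L\ge C\log n\log\log n$. In $\Z_2^d$ the product of two logarithms is necessary, because random sets contain large affine subspaces \cite{G05,BLLMR}.

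\subsection{From norm comparison to exact recovery}\label{mechanism}
Suppose that $\|h\|_2\le\sqrt L\|h\|_1$ for every $h$ with spectrum in $\Sigma$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{nsp}
\|h1_E\|_1\le\sqrt{L|E|/n}\,\|h\|_1\qquad(E\subset G).
\end{equation}
If $f$ is supported in $E$ with $|E|<n/(4L)$, and $h\neq0$, it follows that
$$\|f+h\|_1\ge\|f\|_1+\|h\|_1-2\|h1_E\|_1>\|f\|_1 .$$
So $f$ is the unique solution of the problem
\begin{equation}\label{BP}
\text{minimize }\|g\|_1\quad\text{subject to}\quad\hat g(\xi)=\hat f(\xi)\text{ for all }\xi\notin\Sigma .
\end{equation}
This argument is classical; see \cite{DS89}.

\section{Sharp uncertainty principles for generic sets}\label{upsection}

\subsection{The main results}
Define
\begin{equation}\label{Lstar}
L_*=\frac{\log n+r\log(2+r/\kappa)}{\kappa}.
\end{equation}

\begin{theorem}[Sharp Uncertainty Principle]\label{main}
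Let $\Sigma\subset\Gamma$ be a random set of density $\rho$, where
\begin{equation}\label{range}
\exp\big(-(\log n)^{1/16}\big)\le\kappa\le\tfrac12\log n .
\end{equation}
\begin{itemize}
\item[i)] With probability at least $1-n^{-10}$, every $f$ with spectrum in $\Sigma$ satisfies
\begin{equation}\label{normUP}
\|f\|_2\le C\sqrt{L_*}\,\|f\|_1 .
\end{equation}
In particular, if such an $f\ne0$ is supported in $E$, or merely has half of its $L^1$ mass on $E$, then $|E|\ge cn/L_*$.
\item[ii)] With probability tending to $1$ as $n\to\infty$, uniformly in $G$ and $\rho$, there are $f\neq0$ with spectrum in $\Sigma$ and $E\subset G$ such that
$$|E|\le Cn/L_*,\qquad\|f1_E\|_1\ge\tfrac34\|f\|_1 .$$
In particular, $\|f\|_2\ge c\sqrt{L_*}\|f\|_1$. If $n$ is a power of $2$, then $f$ may be taken to vanish off $E$.
\end{itemize}
\end{theorem}

\begin{remark}
For $G=\Z_N^d$ and fixed $\rho$, the quantity $L_*$ has order $d\log(dN)$. The uncertainty principle becomes
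$$|E|\ge c_\rho\frac{N^d}{d\log(dN)},$$
whereas \eqref{BT} has the denominator $d\log N\cdot\log(d\log N)$. In the sparse regime $\rho=n^{-\gamma}$ of \cite{IM23,IM25}, with $\gamma\le1/2$ and $d$ fixed, we obtain $|E|\ge c_d\gamma n$.
\end{remark}

\begin{remark}
Exact supports can be more rigid than concentration. In cyclic groups of prime order one has $|E|+|\Sigma|\ge n+1$ \cite{Tao}, so the last sentence of part ii) does not extend to all groups.
\end{remark}

Part i) comes from the next theorem, in which the product $\log n\cdot\log L$ of \eqref{BIKcond} is replaced by a sum.

\begin{theorem}[Energy on the observed frequencies]\label{sampling}
Let $\Sigma$ be a random set of density $\rho\in(0,1)$, and let $0<\varepsilon<1$. Suppose that $L\ge C\varepsilon^{-4}$ and
\begin{equation}\label{cond}
\kappa L\ge C\varepsilon^{-6}\big(\log n+r\log L+\log^{16}L\big).
\end{equation}
Then, with probability at least $1-n^{-10}$, every $f$ with $\|f\|_1\le L^{-1/2}\|f\|_2$ satisfies
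$$\sum_{\xi\notin\Sigma}|\hat f(\xi)|^2\ge(1-\varepsilon)(1-\rho)\|f\|_2^2 .$$
\end{theorem}

\begin{remark}
Because of the term $\log^{16}L$, we do not improve Theorem \ref{BIKthm} when very few frequencies are observed, for instance $n^{1/2}$ of them. In particular, we do not decide whether $O(s\log n)$ random frequencies suffice in a cyclic group at every sparsity $s$. The exponents $6$ and $16$ have not been optimized.
\end{remark}

\subsection{Via a restriction estimate for the unstructured part}
Fix $L\ge100$ and put
$$Y=L+\log n,\qquad Q=\lceil\exp(C_0\log^{15}Y)\rceil,\qquad\cL=\log n+r\log L,$$
where $C_0$ is a large absolute constant. A \emph{coset progression} of dimension $v$ is a set
$$H+\{n_1\gamma_1+\dots+n_v\gamma_v:\ n_i\in\Z,\ |n_i|\le N_i\},$$
where $H$ is a subgroup of $\Gamma$. We give it, and each of its translates, the \emph{weight} $1+v+\lceil\log|H|/\log L\rceil$. A single point has weight $1$.

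\begin{definition}[Templates]\label{template}
A \emph{template of cost} $t\in\{1,2,\dots\}$ is a subset of $\Gamma$ that has at most $tQ$ elements and one of the following forms:
\begin{itemize}
\item[(a)] $mV$, where $m\ge1$ and $V\ni0$ is a union of translated coset progressions of total weight at most $t$;
\item[(b)] $X+D$, where $|X|+|D|\le t$;
\item[(c)] $\{\xi:|\hat R(\xi)|>\tau\}$, where $\tau>0$ and $R$ is a product of at most $32t$ factors $1+t^{-1/2}\omega\chi_\eta$ with $\omega\in\cI$ and $\eta\in\Gamma$.
\end{itemize}
For $S\subset\Gamma$, let $\cost(S)$ be the least total cost of a family of templates covering $S$.
\end{definition}

The negative of a template is a template of the same cost. We shall see that there are only $e^{Ct\cL}$ templates of cost $t$. This is the only point at which the rank enters the proof of Theorem \ref{sampling}.

\begin{theorem}[Decomposition of a spectrum]\label{structure}
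Let $1\le\ell\le L$, and let $a:\Gamma\to\mathbb C$ satisfy $\|a\|_2\le1$ and $\|a\|_\infty\le L^{-1/2}$. Put
$$\alpha(\xi)=\Big(\frac{|a(\xi)|^2+|a(-\xi)|^2}2\Big)^{1/2},\quad k_j=4^j\ell,\quad\Delta_j=\{k_j^{-1/2}<\alpha\le2k_j^{-1/2}\}$$
for $1\le j\le j_*$, where $j_*$ is the least index with $k_{j_*}\ge nY$. There is a set $U\supset\Gamma\setminus\bigcup_j\Delta_j$ such that
\begin{equation}\label{cheap}
\sum_j\frac{\cost(\Delta_j\setminus U)}{k_j}\le\frac C\ell
\end{equation}
and
\begin{equation}\label{L4}
\sum_{\xi\in U}a(\xi)\chi_\xi=h'+h'',\qquad\|h'\|_4\le C\ell^{1/4},\qquad\|h''\|_2\le CY^{-1/2}.
\end{equation}
\end{theorem}

If $a=\hat f$, pairing \eqref{L4} with $f$ gives the restriction estimate
\begin{equation}\label{restr}
\sum_{\xi\in U}|\hat f(\xi)|^2\le C\ell^{1/4}\|f\|_{4/3}+CY^{-1/2}.
\end{equation}
It is essential that the same $\ell$ appears in \eqref{cheap} and \eqref{L4}, with no logarithmic loss.

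\begin{remark}[Sources of the ideas]
Additive energy is used to prove $(4/3,2)$ restriction estimates in \cite{IM23}. Our deduction of Theorem \ref{sampling} from Theorem \ref{structure} uses the entropic descent of \cite{BIK2,BIK3}, in which one relative entropy pays for the corrections at all levels. The difference is that we correct only inside templates, where recording a correction costs $\log Q$ instead of $\log n$.

The contrast between $\log n$ for cyclic groups and $\log n\log\log n$ for $\Z_2^d$ was found by Green \cite{G05} for cliques in random Cayley graphs; see \cite{GM,CFPY,AP} for later counting and covering arguments in that setting. Subsets of small dimension in sets of large energy are studied in \cite{SY,SS}, and Lemma \ref{regular}\,i) is a relative version of the bound of Shkredov and Yekhanin \cite{SY} for popular differences. Section \ref{largesec} draws on Maurey's empirical method, on Riesz products, and on the Lindeberg and Stein approaches to the central limit theorem. The examples for Theorem \ref{main}\,ii) adapt the coset obstructions of \cite{G05,BLM,BLLMR}.
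\end{remark}

\section{Signal recovery}\label{ersection}

A signal is \emph{$s$-sparse} if its support has at most $s$ points.

\begin{corollary}[The threshold for exact recovery]\label{recovery}
Suppose that the unobserved frequencies form a random set $\Sigma$ whose density satisfies \eqref{range}.
\begin{itemize}
\item[i)] If $s\le cn/L_*$, then with probability at least $1-n^{-10}$ every $s$-sparse signal $f$ is the unique solution of \eqref{BP}.
\item[ii)] If $s\ge Cn/L_*$, then with probability $1-o(1)$ some $s$-sparse signal $f$ is not a solution of \eqref{BP}.
\end{itemize}
\end{corollary}

\begin{proof}
Part i) follows from \eqref{normUP} and Section \ref{mechanism}. For ii), take $f$ and $E$ from Theorem \ref{main}\,ii). The signals $f1_E$ and $-f1_{G\setminus E}$ have the same Fourier coefficients off $\Sigma$. The first is $s$-sparse, and the second has smaller $L^1$ norm.
\end{proof}

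For example, if each frequency in $\Z_N$ is lost with probability $1/2$, the threshold has order $N/\log N$, whatever the factorization of $N$. At fixed density we also obtain a restricted isometry.

\begin{corollary}
Fix $\rho,\varepsilon\in(0,1)$, let $\Sigma$ be a random set of density $\rho$, and let $s\le c_{\rho,\varepsilon}\,n/(\log n+r\log r)$. With probability at least $1-2n^{-10}$, every $s$-sparse $f$ satisfies
$$(1-\varepsilon)\|f\|_2^2\le\frac1{1-\rho}\sum_{\xi\notin\Sigma}|\hat f(\xi)|^2\le(1+\varepsilon)\|f\|_2^2 .$$
\end{corollary}

\begin{proof}
We have $\|f\|_1\le\sqrt{s/n}\,\|f\|_2$. Apply Theorem \ref{sampling} to $\Sigma$ and to its complement, with accuracy $\varepsilon(1-\rho)$ and $L=C_{\rho,\varepsilon}(\log n+r\log r)$. The first application gives the lower bound. The second gives the upper bound, by Plancherel's identity.
\end{proof}

\section{Proof of Theorems}\label{proofs}

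\subsection{Two combinatorial lemmas}
We need the following consequence of the Balog--Szemer\'edi--Gowers theorem and a theorem of Sanders.

\begin{theorem}[\cite{TV,S12}]\label{sanders}
Let $M\ge2$, and let $X\subset\Gamma$ be nonempty with $\En(X)\ge|X|^3/M^2$. There is a coset progression $P$ of dimension at most $C\log^6M$ and size at most $M^C|X|$, some translate of which contains at least $\exp(-C\log^7M)|X|$ points of $X$.
\end{theorem}

Indeed, the Balog--Szemer\'edi--Gowers theorem gives $A\subset X$ with $|A|\ge M^{-C}|X|$ and $|A+A|\le M^C|A|$. By \cite[Theorem 1.1]{S12}, the set $2A-2A$ contains a coset progression $P$ of the stated dimension with $|P|\ge\exp(-C\log^7M)|A|$. The Pl\"unnecke--Ruzsa inequality gives $|A+P|\le M^C|A|$, and some translate of $P$ contains at least $|A||P|/|A+P|$ points of $A$.

The first lemma covers all but a part of small energy, using few distinct progressions.

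\begin{lemma}\label{cover}
Let $\Delta\subset\Gamma$ be symmetric, $|\Delta|\le k$ and $M\ge2$. There is a symmetric $\Delta'\subset\Delta$ with $\En(\Delta\setminus\Delta')\le k^3M^{-3/2}$ which is covered by $\exp(C\log^{14}M)$ translates of a union of at most $32M$ coset progressions. Each progression has dimension at most $C\log^6M$ and size at most $M^Ck$.
\end{lemma}

\begin{proof}
We remove pieces from $\Delta$ as long as the remainder has energy greater than $k^3M^{-3/2}$. Choose a nonempty subset $X$ of the remainder that maximizes $\En(X)/|X|^{3/2}$. This ratio exceeds $(k/M)^{3/2}$. Hence $\En(X)\ge|X|^3M^{-3/2}$ and, since $\En(X)\le|X|^3$, also $|X|\ge k/M$. Take $P$ from Theorem \ref{sanders}, let $\gamma=\exp(-C\log^7M)$ be the proportion given there, and put $T=\lceil24M^{3/2}/\gamma\rceil$.

Cover $X$ by translates of $P$, each time choosing one with the most uncovered points. Let $X_i$ be the part covered by the first $T^i$ translates, and let $y_i=|X_i|/|X|$. Then $y_0\ge\gamma$, and no translate of $P$ contains more than $|X|/T^{i+1}$ points of $X\setminus X_{i+1}$.

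An additive quadruple of $X$ that lies neither in $X_{i+1}$ nor in $X\setminus X_i$ has an entry $x\in X_i$ and another entry $x'\in X\setminus X_{i+1}$. Fix their positions and the other two entries. Then $x'$ lies in a fixed translate of $X_i$ or $-X_i$. Since $P=-P$, this leaves at most $|X|/T$ choices. Therefore
$$\En(X)\le\En(X_{i+1})+\En(X\setminus X_i)+12|X|^3/T .$$
By the choice of $X$, we get $1\le y_{i+1}^{3/2}+(1-y_i)^{3/2}+\gamma/2$, and so $y_{i+1}^{3/2}\ge y_i/2$. Thus $y_{i+1}\ge2y_i$ whenever $y_i\le1/32$, and $y_i\ge1/32$ for some $i\le\log_2(1/\gamma)$.

Remove $X_i\cup(-X_i)$. This set has at least $k/(32M)$ points and is covered by $2T^i\le\exp(C\log^{14}M)$ translates of $P$. The process stops after at most $32M$ steps, and $\Delta'$ is the union of the removed sets.
\end{proof}

Given a symmetric set $B$, call $(x_1,x_2,x_3,x_4)$ \emph{$B$-generic} if $x_1+x_2+x_3+x_4=0$ and $x_i+x_j\notin B$ for all $i\ne j$.

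\begin{lemma}\label{regular}
Let $A\subset\Gamma$ be symmetric, $|A|\le k$ and $2\le M\le k$. Suppose that $A$ is covered by $2^b$ translates of a symmetric set $P\ni0$, where $b\ge1$ is an integer. There is a symmetric set $V\supset P$ with $|V\setminus P|\le CMb^2$ such that, for $B=(8b+2)V$:
\begin{itemize}
\item[i)] each $s\notin B$ has at most $k/M$ representations $s=x+y$ with $(x,y)\in A^2$;
\item[ii)] $A^4$ contains at most $4k^3/M^2$ quadruples that are $B$-generic.
\end{itemize}
\end{lemma}

\begin{proof}
Partition $A$ into at most $2^b$ \emph{cells}, each contained in a translate of $P$. Two points of one cell differ by an element of $2P$.

\emph{Popular sums.} Call $s$ popular if it has more than $k/M$ representations. Let $\Lambda$ be a maximal set of popular elements such that no signed sum of between $1$ and $2b$ distinct elements of $\Lambda$ lies in $2P$. We claim that $|\Lambda|\le10Mb$.

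Suppose not. On two copies of $A$, join $x$ to $y$ when $x+y\in\Lambda$, and label this edge by $x+y$. The graph has at most $2k$ vertices and more than $10bk$ edges, so it has a subgraph of minimum degree greater than $5b$. From a fixed vertex $x_0$ of the subgraph there start more than $(4b)^b$ walks of length $b$ with distinct labels. Color $\Lambda$ red and blue at random. For some coloring, more than $(2b)^b$ of these walks have red labels at all odd steps and blue labels at all even steps. Such a walk ends at
$$(-1)^b\Big(x_0-\sum\text{red labels}+\sum\text{blue labels}\Big).$$
A set of labels belongs to at most $b!$ walks, so more than $2^b$ sets occur. Two walks with different sets of labels therefore end in the same cell. Subtracting their endpoints contradicts the choice of $\Lambda$, and the claim follows.

Put $V_0=P\cup\Lambda\cup(-\Lambda)$. By maximality, every popular element lies in $(2b+1)V_0$. Hence i) holds for every $V\supset V_0$.

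\emph{Generic quadruples.} We construct symmetric sets $V_0\subset V_1\subset\dots\subset V_{b+1}$. Given $V_i$, put $B_i=(8b+2)V_i$. Let $A_i$ be the largest subset of $A$ in which each point is the first entry of at least $k^2/M^2$ quadruples from that subset which are $B_i$-generic. This property is preserved by unions and by negation, so $A_i$ is well defined and symmetric. The sets $A_i$ decrease as $V_i$ increases.

In each cell that meets $A_i$, choose a representative $x^*\in A_i$. Consider the bipartite graph of the pairs $(y,z)$ for which $(x^*,y,z,-x^*-y-z)$ is a $B_i$-generic quadruple in $A_i^4$. It has at least $k^2/M^2$ edges, and its degrees are at most $k/M$ by i). Keep each vertex of two copies of $A$ independently with probability $M/k$, and let $Z$ be the number of surviving edges. Then
$$\Ex Z\ge1,\qquad\Ex Z^2\le(\Ex Z)^2+3\,\Ex Z,$$
so $\Prob(Z>0)\ge1/4$. Repeat the sampling $10(b+1)$ times. With probability at least $3/4$, every representative has a surviving edge in some repetition. With probability at least $1/2$, at most $40(b+1)M$ points are kept in total. Fix an outcome with both properties, and obtain $V_{i+1}$ by adding the kept points and their negatives to $V_i$. Then each $x^*$ has a partner $x'=x^*+y+z$ with
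\begin{equation}\label{partner}
x'\in A_i,\qquad x'-x^*\in2V_{i+1}\setminus B_i .
\end{equation}

We show by induction that, for $i\le b+1$ and $x\in A_i$, the set $x+4iV_i$ meets at least $2^i$ cells. This is clear for $i=0$. Let $i\le b$ and $x\in A_{i+1}$. Let $x^*\in A_i$ be the representative of its cell, and let $x'$ be as in \eqref{partner}. The sets $x^*+4iV_i$ and $x'+4iV_i$ lie in $x+4(i+1)V_{i+1}$, and each meets at least $2^i$ cells. No cell meets both, since otherwise $x'-x^*\in(8i+2)V_i\subset B_i$. This completes the induction.

There are at most $2^b$ cells, so $A_{b+1}$ is empty. Put $V=V_{b+1}$. We can then delete the points of $A$ one at a time, destroying fewer than $4k^2/M^2$ of the $B$-generic quadruples at each step. This proves ii).
\end{proof}

\subsection{Proof of Theorem \ref{structure}: the large coefficients}\label{smallsec}
The sets $\Delta_j$ are symmetric, and $\|\alpha\|_2\le1$. Put
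$$\mu_j=|\Delta_j|/k_j,\qquad\nu_j=\sum_{i\le j}2^{i-j}\mu_i .$$
We shall use the elementary facts
\begin{equation}\label{levels}
\sum_j\mu_j\le1,\quad\sum_j\nu_j\le2,\quad\sum_{i\le j}|\Delta_i|\le k_j,\quad\sum_{i\le j}\frac{|\Delta_i|}{\sqrt{k_i}}=\nu_j\sqrt{k_j},\quad j_*\le CY .
\end{equation}
Outside $\bigcup_j\Delta_j$ we have $\alpha\le(nY)^{-1/2}$. These frequencies are placed in $U$, and they contribute at most $CY^{-1/2}$ to $\|h''\|_2$. By the triangle inequality we may treat the levels with $k_j\le Y^{64}$ separately from those with $k_j>Y^{64}$. In this subsection all levels satisfy $k_j\le Y^{64}$, so $j\le C\log Y$.

\emph{Construction.} Put $M_j=4^{9j/10}$. Apply Lemma \ref{cover} to $\Delta_j,k_j,M_j$ to obtain $\Delta_j'$, and place $\Delta_j\setminus\Delta_j'$ in $U$. Since $|a|\le3k_j^{-1/2}$ on $\Delta_j$, these sets contribute to $\|h'\|_4$ at most
$$\sum_j3\big(k_jM_j^{-3/2}\big)^{1/4}\le C\ell^{1/4}.$$

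Each progression used at level $j$ has weight at most $Cj^6$, because $\ell\le L$. The set $\bigcup_{i\le j}\Delta_i'$ is covered by $2^{b_j}$ translates of the union of $\{0\}$ and all progressions used up to level $j$, where $b_j\le Cj^{14}$. Apply Lemma \ref{regular} to this set with the parameters $k_j,M_j$. We obtain $B_j=(8b_j+2)V_j$, where $V_j$ has total weight at most $CM_jj^{28}$ and $|V_j|\le Y^C$.

As long as some translate of $B_j$ contains more than $\ell$ remaining points of $\Delta_j'$, remove that translate and its negative. The final remainder $U_j$ is symmetric, and
\begin{equation}\label{light}
|U_j\cap(x+B_j)|\le\ell\qquad(x\in\Gamma).
\end{equation}
Place $U_j$ in $U$. The removed points lie in $X_j+B_j\subset(8b_j+3)(X_j\cup V_j)$, for a set $X_j$ with $|X_j|\le2|\Delta_j|/\ell$. This sumset has at most $Y^{Cb_j}\le Q$ elements if $C_0$ is large enough, so it is a template of type (a). Consequently
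$$\sum_j\frac{\cost(\Delta_j\setminus U)}{k_j}\le\frac1\ell\sum_j\big(2\mu_j+Cj^{28}4^{-j/10}\big)\le\frac C\ell .$$

\emph{The fourth moment.} Let $\beta=\sum_jk_j^{-1/2}1_{U_j}$. This function is even and $\|\beta\|_2\le1$. We have
$$\Big\|\sum_j\sum_{\xi\in U_j}a(\xi)\chi_\xi\Big\|_4^4\le C\sum_{j_1\le j_2\le j_3\le j_4}\ \sum_{\substack{x_i\in U_{j_i}\\x_1+x_2+x_3+x_4=0}}\beta(x_1)\beta(x_2)\beta(x_3)\beta(x_4).$$
Fix $j=j_4$. If a quadruple is not $B_j$-generic, then $x_4+x_i\in B_j$ for some $i\le3$, because $B_j$ is symmetric and the entries add up to zero. Given $x_i$, there are at most $\ell$ choices of $x_4$, by \eqref{light}. The sum over the other two entries is at most $\|\beta*\beta\|_\infty\le1$. By \eqref{levels}, these quadruples contribute at most $3\ell\nu_j$.

Now fix $j_1,j_2,j_3$ as well. By the two parts of Lemma \ref{regular}, the number of $B_j$-generic quadruples is at most $k_{j_1}k_{j_2}k_j/M_j$ and at most $4k_j^3/M_j^2$. Their contribution is therefore at most
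$$\min\Big\{\frac{k_{j_1}^{1/2}k_j^{1/2}}{M_j},\ \frac{4k_j^{5/2}}{k_{j_1}^{3/2}M_j^2}\Big\}\le\frac{2k_j}{M_j^{5/4}}=2\ell\,4^{-j/8},$$
where we used $\min\{x,y\}\le x^{3/4}y^{1/4}$. Hence the fourth moment is at most $C\ell\sum_j(\nu_j+j^34^{-j/8})\le C\ell$, as required.

\subsection{Proof of Theorem \ref{structure}: the small coefficients}\label{largesec}
In this subsection all levels satisfy $k_j>Y^{64}$. As long as some template of cost $t$ contains more than $\ell t$ remaining points of $\Delta_j$, remove that template and its negative. Place the final remainder $U_j$ in $U$. It is symmetric, and
\begin{equation}\label{thin}
|U_j\cap S|\le\ell t\quad\text{for every $t$ and every template $S$ of cost $t$.}
\end{equation}
Also $\cost(\Delta_j\setminus U_j)\le2|\Delta_j|/\ell$, which completes the proof of \eqref{cheap}.

Let $h_j$ be the real part of $\sum_{\xi\in U_j}a(\xi)\chi_\xi$; the imaginary parts are handled in the same way. Then $|\hat h_j|\le\alpha1_{U_j}$. Put $h=\sum_jh_j$, $\theta=1/Y$ and
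$$\Phi(u)=\theta^{-4}\big(\cos\theta u-1+\tfrac12\theta^2u^2\big).$$
For real $u$, considering $|\theta u|\le1$ and $|\theta u|>1$ separately gives
\begin{equation}\label{Phi}
\Phi(u)\ge c\min\{u^4,Y^2u^2\},\qquad\theta^2\Phi'(u)^2+\Phi''(u)^2\le C\Phi(u).
\end{equation}

\begin{lemma}\label{stein}
Let $g=\sum_{i<j}h_i+sh_j$ with $0\le s\le1$, and put $\nu=2\nu_j+1/Y$. Then
$$\Big|\int\Phi'(g)h_j\Big|\le C\nu\Big(\ell\int\Phi(g)\Big)^{1/2}+\frac CY .$$
\end{lemma}

The lemma finishes the proof of the theorem. Indeed, let $I$ be the maximum of $\int\Phi(g)$ over all $j$ and $s$. Integrating in $s$, summing in $j$ and using \eqref{levels}, we get $I\le C\sqrt{\ell I}+C$. Thus $\int\Phi(h)\le C\ell$. By \eqref{Phi},
$$\|h1_{|h|\le Y}\|_4^4\le C\ell,\qquad\|h1_{|h|>Y}\|_2^2\le C\ell/Y^2\le C/Y,$$
and \eqref{L4} follows.

\begin{proof}[Proof of Lemma \ref{stein}]
Write $k=k_j$. We have $\|\hat g\|_2\le1$, $\|\hat g\|_\infty\le2Y^{-32}$, $\|\hat g\|_1\le2\nu_j\sqrt k$ and $1/Y\le\nu\le3$.

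\emph{Step 1: there are few popular differences.} Define
$$w(z)=k^{-1/2}\sum_{\xi\in U_j}|\hat g(\xi-z)|\le\nu,\qquad D=\{0\}\cup\{z:w(z)\ge Y^{-13}\}.$$
Let $D'$ be any nonempty set with $|D'|\le Y^{15}$. Successively remove from $U_j$ translates of $D'$ that contain more than $2\ell$ remaining points. If $v$ translates have removed the set $Z$, then \eqref{thin} for templates of type (b) gives $2\ell v\le|Z|\le\ell(v+|D'|)$. So $v\le|D'|$ and $|Z|\le2\ell|D'|$. At the end, each translate of $D'$ contains at most $2\ell$ points of $U_j\setminus Z$. Hence
$$\sum_{z\in D'}w(z)=k^{-1/2}\sum_\eta|\hat g(\eta)|\,|U_j\cap(\eta+D')|\le2\ell k^{-1/2}\big(\|\hat g\|_1+|D'|^2\big)\le2\ell\nu .$$
If $|D|>Y^{15}$, a subset $D'\subset D\setminus\{0\}$ of size $\lfloor Y^{15}\rfloor$ would give $Y^2/2\le6Y$, which is false. Therefore
\begin{equation}\label{Dsmall}
|D|\le Y^{15},\qquad\sum_{z\in D}w(z)\le2\ell\nu .
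\end{equation}
Put $g_\xi=\sum_{z\in D}\hat g(\xi-z)\chi_{\xi-z}$. Then $\|g_\xi\|_\infty\le1$ and $\sum_\xi\|g_\xi\|_2^2\le|D|$.

\emph{Step 2: a random Riesz product.} Let
$$t=\lceil\theta^2\nu^2k\rceil,\qquad\tau=Y^{-4}k^{-1/2},$$
so that $Y^{-4}k\le t\le2\theta^2\nu^2k$. We claim that all but $C\ell t$ of the points $\xi\in U_j$ satisfy, for both signs,
\begin{equation}\label{good}
\Big|\int e^{\pm\ii\theta(g-g_\xi)}\overline{\chi_\xi}\Big|\le2\tau .
\end{equation}
We treat the plus sign; for the other, replace $g$ by $-g$. Choose $\lambda(\eta,\omega)\ge0$ with
$$\ii\theta\hat g(\eta)=t^{-1/2}\sum_{\omega\in\cI}\omega\lambda(\eta,\omega),\qquad\lambda(\eta):=\sum_\omega\lambda(\eta,\omega)\le2\theta\sqrt t\,|\hat g(\eta)| .$$
Since $\theta\nu\sqrt k\le\sqrt t$, we have
\begin{equation}\label{lam}
\sum_\eta\lambda(\eta)\le2t,\qquad\sum_{\xi\in U_j}\lambda(\xi-z)\le\frac{2t}\nu\,w(z).
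\end{equation}
Let $N(\eta,\omega)$ be independent Poisson variables with means $\lambda(\eta,\omega)$, and set
$$R=\prod_{\eta,\omega}\big(1+t^{-1/2}\omega\chi_\eta\big)^{N(\eta,\omega)} .$$
We use the formula $\Ex x^N=e^{\lambda(x-1)}$ for a Poisson variable of mean $\lambda$. Since $g$ is real, at each point of $G$,
$$\Ex R=e^{\ii\theta g},\qquad\Ex|R|^2=\exp\Big(2\re(\ii\theta g)+t^{-1}\sum_\eta\lambda(\eta)\Big)\le e^2 .$$

Let $\mathcal E_\xi$ be the event that $N(\eta,\omega)=0$ for all $\eta\in\xi-D$ and all $\omega$. Conditioning on it leaves the other variables independent and Poisson. So $\Ex(\hat R(\xi)\mid\mathcal E_\xi)$ is the integral in \eqref{good}. By \eqref{Dsmall} and \eqref{lam},
$$\sum_{\xi\in U_j}\sum_{z\in D}\lambda(\xi-z)\le4\ell t .$$
After discarding at most $4\ell t$ points $\xi$, we may assume that $\Prob(\mathcal E_\xi)\ge1/e$.

The Poisson Poincar\'e inequality \cite[Chapter 18]{LP} states that a square integrable function $F$ of independent Poisson variables $N=(N_i)$ with means $\lambda_i$ satisfies $\Var F\le\sum_i\lambda_i\Ex|F(N+e_i)-F(N)|^2$. Increasing $N(\eta,\omega)$ by one changes $\hat R(\xi)$ by $t^{-1/2}\omega\hat R(\xi-\eta)$. Hence
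$$\Var(\hat R(\xi)\mid\mathcal E_\xi)\le\frac1t\sum_{z\notin D}\lambda(\xi-z)\,\Ex\big(|\hat R(z)|^2\mid\mathcal E_\xi\big)\le\frac et\sum_{z\notin D}\lambda(\xi-z)\,\Ex|\hat R(z)|^2 .$$
By \eqref{lam}, the definition of $D$ and Plancherel's identity, these variances add up to at most $2e^3\nu^{-1}Y^{-13}\le CY^{-12}$. After discarding at most $CY^{-4}k\le Ct$ further points, we may assume that each variance is at most $\tau^2/4$.

Suppose that a remaining $\xi$ violates \eqref{good}. By Chebyshev's inequality, it belongs to $S=\{|\hat R|>\tau\}$ with probability at least $3/(4e)>1/4$. Let $\mathcal A$ be the event that $R$ has at most $32t$ factors and $\|R\|_2^2\le128$. By Markov's inequality, $\Prob(\mathcal A)\ge7/8$. On $\mathcal A$ we have $|S|\le128Y^8k\le tQ$, so $S$ is a template of type (c) and cost $t$. Thus \eqref{thin} gives
$$\Ex\big(1_{\mathcal A}|S\cap U_j|\big)\le\ell t .$$
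Each violating point contributes at least $1/8$ to the left side. There are therefore at most $8\ell t$ of them, and the claim is proved.

\emph{Step 3: conclusion.} Since $h_j$ is real,
\begin{equation}\label{pair}
\int\Phi'(g)h_j=\sum_{\xi\in U_j}\overline{\hat h_j(\xi)}\,\widehat{\Phi'(g)}(\xi),\qquad|\hat h_j|\le2k^{-1/2}.
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{Phi}, the points that violate \eqref{good} contribute at most
$$C\sqrt{\ell t/k}\,\|\Phi'(g)\|_2\le C\nu\sqrt\ell\,\theta\|\Phi'(g)\|_2\le C\nu\Big(\ell\int\Phi(g)\Big)^{1/2}.$$

Call the other points good. We have $\Phi'(u)=\theta^{-2}u-\theta^{-3}\sin\theta u$, and the Fourier coefficient of $g-g_\xi$ at $\xi$ vanishes because $0\in D$. So for good $\xi$ the coefficient of $\Phi'(g-g_\xi)$ at $\xi$ has modulus at most $2Y^3\tau$. In the strip $|\operatorname{Im}u|\le1$ we have $|\Phi'''(u)|\le CY$. Taylor's formula now gives
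$$\widehat{\Phi'(g)}(\xi)=\int\Phi''(g)g_\xi\overline{\chi_\xi}+O\big(Y^3\tau+Y\|g_\xi\|_2^2\big).$$
The error terms contribute $O(Y^{-1}+Y|D|k^{-1/2})=O(1/Y)$ to \eqref{pair}. The main terms contribute $\int\Phi''(g)W$, where
$$W=\sum_{z\in D}\chi_{-z}\sum_{\xi\text{ good}}\overline{\hat h_j(\xi)}\,\hat g(\xi-z).$$
By \eqref{Dsmall}, $\|W\|_2^2\le4\sum_{z\in D}w(z)^2\le8\ell\nu^2$. The Cauchy--Schwarz inequality and \eqref{Phi} complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{sampling}}
Let $\delta=c\varepsilon$ with $c$ sufficiently small, and put $p=1-\rho$ and $\ell=\delta^4L$. By hypothesis we may assume that $\ell\ge1$ and $L\ge100$.

\emph{Step 1: counting templates.} The group $\Gamma$ has at most $v^r$ subgroups of order $v$. Indeed, by duality it suffices to count the subgroups of index $v$ in $\Z^r$. Each is reached by a chain whose successive indices are the prime factors of $v$ in a fixed order, and a lattice of rank $r$ has at most $q^r$ subgroups of prime index $q$.

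A translated coset progression of weight $u$ is specified by a subgroup of order at most $L^u$, at most $u$ group elements, and at most $u$ side lengths, which may be taken at most $n$. So there are at most $e^{Cu\cL}$ of them. In Definition \ref{template}(a) we may take $m\le n$, because the sets $mV$ increase and then stabilize. There are thus at most $e^{Ct\cL}$ templates of type (a) and cost $t$. For types (b) and (c), the numbers are at most $(n+1)^{2t}$ and $(n+1)(4n+1)^{32t}$. It follows that there are at most $e^{Ct\cL}$ lists of templates of total cost $t$, for each $t\ge0$.

\emph{Step 2: entropic descent inside the templates.} This step follows \cite{BIK2,BIK3}. Let $\|f\|_2=1$ and $\|f\|_1\le L^{-1/2}$, and apply Theorem \ref{structure} to $a=\hat f$. By H\"older's inequality, $\|f\|_{4/3}\le L^{-1/4}$. So \eqref{restr} gives
\begin{equation}\label{Umass}
\sum_{\xi\in U}|a(\xi)|^2\le C\delta .
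\end{equation}
Let $S_j\supset\Delta_j\setminus U$ be a union of templates of total cost $t_j=\cost(\Delta_j\setminus U)$. Then $|S_j|\le t_jQ$.

Give $G\times\cI$ the uniform probability measure, and put $\sigma=2L^{-1/2}$. For a probability density $v$ on this space, define
$$b_v(\xi)=\sigma\int v(x,\omega)\,\omega\overline{\chi_\xi(x)} .$$
Write $f=\sum_\omega\omega f_\omega$, where the $f_\omega$ are the positive and negative parts of the real and imaginary parts of $f$. The function $u_0(x,\omega)=4f_\omega(x)/\sigma$ has $\int u_0\le1$ and $\int u_0^2=L$. So $u=u_0+1-\int u_0$ is a density with $b_u=a$ and $\int u^2\le L+1$. The relative entropy $\mathrm D(u\|v)=\int u\log(u/v)$ is nonnegative, and $\mathrm D(u\|1)\le2\log L$ by Jensen's inequality.

Start with $v=1$ and treat the levels $j=1,\dots,j_*$ in order. Put $\tau_j=\delta k_j^{-1/2}$ and $\eta_j=\tau_j/\sigma$. If $|a(\xi)-b_v(\xi)|>2\tau_j$ for some $\xi\in S_j$, there is $\zeta\in\cI$ such that $\phi=\re(\zeta\omega\overline{\chi_\xi})$ satisfies $\int(u-v)\phi>\eta_j$. In that case replace $v$ by the density proportional to $ve^{\eta_j\phi}$. Since $|\phi|\le1$, Hoeffding's lemma shows that $\mathrm D(u\|v)$ changes by
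$$-\eta_j\int u\phi+\log\int ve^{\eta_j\phi}\le-\eta_j\int(u-v)\phi+\frac{\eta_j^2}2\le-\frac{\delta^2L}{8k_j}.$$
So after a finite number $J_j$ of corrections we reach a function $b_j=b_v$ with $|a-b_j|\le2\tau_j$ on $S_j$. We then pass to the next level, keeping $v$. Adding up the decreases,
\begin{equation}\label{corrections}
\sum_j\frac{J_j}{k_j}\le\frac{16\log L}{\delta^2L}.
\end{equation}

Define functions on $\Gamma$ by $m_0=0$ and
$$m_j=\max\Big\{m_{j-1},\ 1_{S_j}\min\big\{(|b_j|-2\tau_j)_+,\,3k_j^{-1/2}\big\}\Big\},\qquad w_j=m_j^2-m_{j-1}^2 .$$
Then $0\le w_j\le9/k_j$ and $\sum_jw_j=m_{j_*}^2\le|a|^2$. On $\Delta_j\setminus U$ we have $m_{j_*}\ge|a|-4\tau_j\ge|a|-4\delta\alpha$. Together with \eqref{Umass}, this gives
\begin{equation}\label{mass}
\sum_j\sum_\xi w_j(\xi)\ge1-C\delta .
\end{equation}

\emph{Step 3: counting records.} The \emph{record} of level $i$ consists of $t_i$, $J_i$, the list of templates forming $S_i$, and the multiset of the pairs $(\xi,\zeta)$ used in the corrections. The updates commute, so $w_j$ is determined by the records of the levels $i\le j$. The number of possible records with given values $t,J\ge0$ is at most
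$$e^{Ct\cL}\binom{4tQ+J}J\le e^{Ct\cL}Q^J(1+1/Q)^{4tQ+J}\le e^{C(t\cL+J\log Q)} .$$
To a sequence of $j$ records assign the number
$$\cH_j=C_1\sum_{i\le j}\big((t_i+1)\cL+J_i\log Q\big).$$
If $C_1$ is large, the sum of $e^{-\cH_j}$ over all sequences of length $j$ is at most $(n^{-10}/2)^j$. The sum over all $j\ge1$ is then at most $n^{-10}$. For the records produced by $f$, geometric summation, \eqref{cheap} and \eqref{corrections} give
\begin{equation}\label{budget}
\sum_j\frac{\cH_j}{k_j}\le C\Big(\frac\cL\ell+\frac{\log Q\log L}{\delta^2L}\Big)\le\delta^2\kappa .
\end{equation}
The last inequality follows from \eqref{cond}, since $\log Q\log L\le C\log^{16}Y\le C(\log^{16}L+\log n)$.

\emph{Step 4: the random set.} Let $y=\delta(1+\kappa)$. For $0\le z\le y$, convexity gives $\rho(e^z-1)\le\delta\rho e^{1+\kappa}\le3\delta$. The derivative of $-\log(\rho+pe^{-z})$ equals $p/(1+\rho(e^z-1))$, so
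$$\log(\rho+pe^{-z})\le-\frac{pz}{1+3\delta}\qquad(0\le z\le y).$$
Fix a sequence of $j$ records, and apply this with $z=yk_jw_j(\xi)/9$ for each $\xi$. Note that $1/y\le p/(\delta\kappa)$, because $e^{-\kappa}(1+\kappa)\le1$. By independence and the exponential Markov inequality,
$$\sum_{\xi\notin\Sigma}w_j(\xi)\ge\frac p{1+3\delta}\sum_\xi w_j(\xi)-\frac{9p\,\cH_j}{\delta\kappa k_j}$$
outside an event of probability at most $e^{-\cH_j}$. By Step 3, with probability at least $1-n^{-10}$ this holds for all sequences of records at once. On that event, for every $f$ as above, we sum over $j$ and use \eqref{mass} and \eqref{budget} to obtain
$$\sum_{\xi\notin\Sigma}|\hat f(\xi)|^2\ge p\,\frac{1-C\delta}{1+3\delta}-9\delta p\ge(1-\varepsilon)p .$$
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{main}}
Put $x=r/\kappa$. By \eqref{Lstar}, \eqref{range} and $r\le\log_2n$,
\begin{equation}\label{sizes}
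L_*\ge2,\qquad x\le2L_*,\qquad\log L_*+\log(2+x)\le C(\log n)^{1/16}.
\end{equation}

\emph{Part i).} We have $x\log L_*\le2L_*$. This follows from \eqref{Lstar} if $L_*\le(2+x)^2$, and from $x\le\sqrt{L_*}$ otherwise. Hence, for $L=KL_*$ with $K\ge3$,
$$\log n+r\log L+\log^{16}L\le C(\log K)^{16}\kappa L_* .$$
So Theorem \ref{sampling} applies with $\varepsilon=1/2$ when $K$ is a large absolute constant. A nonzero $f$ with spectrum in $\Sigma$ has no energy off $\Sigma$, and must therefore satisfy $\|f\|_1>L^{-1/2}\|f\|_2$. This is \eqref{normUP}, and the bound on $|E|$ follows from \eqref{nsp}.

\emph{Part ii).} If $L_*\le20000$, take $E=G$ and let $f$ be a character from $\Sigma$, which is nonempty with probability $1-o(1)$. Otherwise let $L$ be the power of $2$ with $L_*/100<L\le L_*/50$, so that $L\ge200$.

Call a \emph{block} a set
$$P=H+\{0,1,\dots,t-1\}\gamma,\qquad t=\lceil L/|H|\rceil,$$
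where $H$ is a subgroup, $\gamma$ has prime order $q$ modulo $H$, and $|H|<L\le q|H|$. Then $t\le q$ and $L\le|P|\le2L$. A composition series shows that every abelian group of order at least $L$ contains a block. In a $2$-group every block is a subgroup. We first show that, with probability $1-o(1)$, the set $\Sigma$ contains a translate of a block.

Suppose that $r\log(2+x)\le\log n$, so that $\kappa L\le\frac1{25}\log n$. A block $P$ has at least $n/|P-P|\ge n/(4L^2)=n^{1-o(1)}$ disjoint translates. They lie in $\Sigma$ independently, each with probability at least $e^{-2\kappa L}\ge n^{-2/25}$. So one of them does with probability $1-o(1)$.

Suppose instead that $r\log(2+x)>\log n$. Then $r\ge c(\log n)^{15/16}$ by \eqref{sizes}. Also $2+x\le L^3$, so
$$\kappa L\le\tfrac1{25}\,r\log(2+x)\le\tfrac18\,r\log L .$$
The group $\Gamma$ contains $\F_q^r$ for some prime $q$. Choose $j\ge1$ with $q^{j-1}<L\le q^j$, and a block $P\subset\F_q^j$. For large $n$ we have $j\le r/4$. Let $Z$ count the injective affine maps $\psi:\F_q^j\to\F_q^r$ with $\psi(P)\subset\Sigma$. If $\psi,\psi'$ are independent uniformly chosen injective affine maps, then
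$$\frac{\Ex Z^2}{(\Ex Z)^2}=\Ex\exp\big(\kappa|\psi(P)\cap\psi'(P)|\big).$$
If their images meet in an affine subspace of dimension $i\ge0$, then $\psi'$ maps some $i+1$ affinely independent points into the image of $\psi$. This has probability at most $q^{j(i+1)}q^{(j-r)(i+1)}\le q^{-r(i+1)/2}$. Since $q^i/(i+1)$ is nondecreasing in $i$, we also have, in this case,
$$\kappa|\psi(P)\cap\psi'(P)|\le\kappa\min\{q^i,2L\}\le\frac{2\kappa L(i+1)}j\le\frac{r(i+1)\log q}4 .$$
Therefore $\Ex Z^2/(\Ex Z)^2\le1+\sum_{i\ge0}q^{-r(i+1)/4}=1+o(1)$, and $Z>0$ with probability $1-o(1)$.

Now let $\xi_0+P\subset\Sigma$, where $P$ is a block. If $P$ is a subgroup, then $f=\sum_{\xi\in\xi_0+P}\chi_\xi$ is supported on the annihilator $P^\perp$, which has at most $n/L$ points. In general, put $u=\lceil t/2\rceil$ and
$$f=\chi_{\xi_0}1_{H^\perp}\Big(\sum_{i=0}^{u-1}\chi_\gamma^i\Big)^2 .$$
The spectrum of $f$ lies in $\xi_0+P$. On $H^\perp$, the character $\chi_\gamma$ takes each of the values $e^{2\pi\ii b/q}$, $-q/2<b\le q/2$, equally often. The $q$ corresponding values of $|f|$ add up to $qu$, and the one indexed by $b\ne0$ is at most $q^2/(4b^2)$. If $K$ is a large absolute constant, the values with $|b|>Kq/u$ thus add up to at most $qu/4$. Let $E$ consist of the points of $H^\perp$ with $|b|\le Kq/u$. Then $\|f1_E\|_1\ge\frac34\|f\|_1$, and
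$$|E|\le\frac{3Kn}{u|H|}\le\frac{6Kn}L\le\frac{Cn}{L_*}.$$
The inequality $\|f\|_2\ge c\sqrt{L_*}\|f\|_1$ follows by Cauchy--Schwarz. \qed

\end{document}
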